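# Sharp noise sensitivity for metric graph Gaussian free fields in dimensions three, four and five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the amount of noise that decorrelates the macroscopic sign clusters of the Gaussian free field (GFF) on the metric graph of $\mathbb Z^d$, for $d\in\{3,4,5\}$. Resample a fraction $\epsilon$ of the edges, or apply Ornstein–Uhlenbeck noise of size $\epsilon$ to the whole field. If $\epsilon\ll N^{-(d-2)/2}$, a crossing event at scale $N$ is unaffected. If $\epsilon\gg N^{-(d-2)/2}$, the macroscopic connections before and after the noise become conditionally independent, at a polynomial rate, given the macroscopic Fourier modes of the field. The threshold is the inverse of the number of pivotal edges. This is the counterpart, in dimensions three to five, of the theorem of Garban, Pete and Schramm for planar percolation.

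## 1. Introduction

This paper studies how the critical clusters of the metric graph GFF respond to small random perturbations. Throughout,
$$d\in\{3,4,5\},\qquad \gamma:=\tfrac d2-1 .$$
Let $\mathbb L^d$ be the set of nearest-neighbor edges of $\mathbb Z^d$. The metric graph $\widetilde{\mathbb Z}^d$ is obtained by replacing each $e\in\mathbb L^d$ with an interval $I_e$ of length $d$. The GFF $\widetilde\phi$ on $\widetilde{\mathbb Z}^d$ is built from two independent ingredients:

1. a discrete GFF $\phi$ on $\mathbb Z^d$, whose covariance is the Green's function $G$ of simple random walk;
2. independent Brownian bridges $\beta_e$ on the intervals $I_e$, with variance parameter $2$, vanishing at both endpoints.

On $I_e$, the field $\widetilde\phi$ is the sum of $\beta_e$ and the linear interpolation of $\phi$. We write $A\overset{\ge0}{\longleftrightarrow}A'$ if a path in $\{\widetilde\phi\ge0\}$ joins $A$ to $A'$, and use similar notation for other level-sets. Let $B(N):=[-N,N]^d\cap\mathbb Z^d$, and let $\partial B(N)$ be its inner boundary.

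Lupu [18] proved that level $0$ is critical, and that the sign clusters are the clusters of the loop soup of intensity $\frac12$. A series of works, including [11, 12, 13, 6], determined the order of the one-arm probability. Moreover, by [6, Theorem 1.2],
$$\mathbb P\big(B(n)\overset{\ge0}{\longleftrightarrow}\partial B(N)\big)\asymp (n/N)^{\gamma},\qquad N>n\ge1. \tag{1.1}$$
Using the two-arm estimates of [8], Cai and Ding [9] showed that distinct macroscopic clusters nearly touch, and that the one-arm event at scale $N$ typically has order $N^\gamma$ pivotal edges. They then constructed the scaling limit of the clusters [10], as a random gluing of Brownian loops. Drewitz, Prévost and Rodriguez [14] showed that macroscopic clusters have macroscopic capacity.

In the plane, pivotal points govern noise sensitivity. Benjamini, Kalai and Schramm [4] proved that crossing events of Bernoulli percolation are noise sensitive, and Schramm and Steif [20] gave polynomial bounds. Garban, Pete and Schramm [15] proved that decorrelation occurs exactly when the noise exceeds the inverse of the expected number of pivotal points. Tassion and Vanneuville [21] found a second proof. There are also results for dependent planar models [1, 16, 22].

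A count of pivotal edges indicates when the noise starts to be felt. It does not show that decorrelation is completed at the same noise level. To our knowledge, a sharp statement of this kind was not available for any percolation model in dimensions three to five.

### 1.1. The noise threshold

For $\epsilon\in(0,1]$, we let $\widetilde\phi^\epsilon$ be either of the following perturbations, and we denote its restriction to $\mathbb Z^d$ by $\phi^\epsilon$.

- **(R)** Keep $\phi$, and resample each bridge $\beta_e$ independently with probability $\epsilon$.
- **(OU)** Set $\widetilde\phi^\epsilon:=\sqrt{1-\epsilon^2}\,\widetilde\phi+\epsilon\widetilde\phi'$, where $\widetilde\phi'$ is an independent copy of $\widetilde\phi$.

Let $\mathsf A_N:=\{B(N)\overset{\ge0}{\longleftrightarrow}\partial B(2N)\}$, and let $\mathsf A_N^\epsilon$ be the same event for $\widetilde\phi^\epsilon$.

**Theorem 1.1.** *For any $d\in\{3,4,5\}$ there exist $C,c>0$ such that for both noises, all $N\ge C$ and all $\epsilon\in(0,1]$,*
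$$\mathbb P\big(\mathsf A_N\,\triangle\,\mathsf A_N^\epsilon\big)\asymp(\epsilon N^{\gamma})\wedge1, \tag{1.2}$$
$$0\le\mathbb E\big[\mathrm{Cov}\big(\mathbb 1_{\mathsf A_N},\mathbb 1_{\mathsf A_N^\epsilon}\mid\phi,\phi^\epsilon\big)\big]\lesssim(\epsilon N^{\gamma})^{-c}. \tag{1.3}$$

The conditioning in (1.3) cannot be dropped. The event $\mathsf A_N$ is correlated with a macroscopic linear statistic of $\phi$ (see (3.4)), and such a statistic survives small noise. The next theorem says that nothing else survives.

### 1.2. The information that survives

For $r\ge1$, let $\mathcal G_r$ be the $\sigma$-field generated by the Fourier modes of $\phi$ at frequencies $\xi\in[-\pi,\pi]^d$ with $1-\frac1d\sum_i\cos\xi_i\le r^{-2}$. After rescaling space by $N$, the modes generating $\mathcal G_{\delta N}$ correspond to the modes of the continuum GFF with frequency $O(1/\delta)$.

For $1\le i\le k$, fix disjoint sets $U_i,V_i\subset\mathbb R^d$, each a finite union of closed cubes. We also allow $V_i$ to be the complement of an open cube. Let $f_{N,i}$ be the indicator that $NU_i\cap\mathbb Z^d$ and $NV_i\cap\mathbb Z^d$ are connected in $\{\widetilde\phi\ge0\}$, or alternatively in $\{\widetilde\phi\le0\}$. For $\Psi:\{0,1\}^k\to[0,1]$, set $g_N:=\Psi(f_{N,1},\dots,f_{N,k})$. Finally, let $\mathcal T_\epsilon F:=\mathbb E[F(\widetilde\phi^\epsilon)\mid\widetilde\phi]$, and let $\|\cdot\|$ denote the norm of $L^2(\mathbb P)$.

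**Theorem 1.2.** *For any $d\in\{3,4,5\}$ there exist $c=c(d)>0$ and $C=C(d,\{U_i,V_i\}_{i\le k})$ such that for both noises, all $\epsilon,\delta\in(0,1]$ and all $N\ge1/\delta$,*
$$\big\|\mathcal T_\epsilon g_N-\mathcal T_\epsilon\mathbb E[g_N\mid\mathcal G_{\delta N}]\big\|\le C\big((\epsilon N^\gamma)^{-c}+\delta^c\big). \tag{1.4}$$

For (R), the operator $\mathcal T_\epsilon$ fixes $\mathbb E[g_N\mid\mathcal G_{\delta N}]$. Thus resampling any fraction $\epsilon\gg N^{-\gamma}$ of the edges produces a fresh sample of the macroscopic connections, conditionally on the macroscopic modes.

### 1.3. The Fourier spectrum

Given $\phi$, the indicator $f:=\mathbb 1_{\mathsf A_N}$ is a function of independent bits. It therefore has an orthogonal Fourier–Walsh decomposition $f=\sum_Sf_S$, indexed by sets of edges. The *spectral sample* $\mathcal S_N$ is the random set with $\mathbb P(\mathcal S_N=S)=\mathbb E[f_S^2]/\mathbb P(\mathsf A_N)$.

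**Theorem 1.3.** *For any $d\in\{3,4,5\}$ there exist $C,c>0$ such that for all $N\ge C$ and $\ell\ge1$,*
$$\mathbb E|\mathcal S_N|\asymp N^\gamma,\qquad \mathbb E|\mathcal S_N|^2\asymp N^{2\gamma},\qquad \mathbb P\big(0<|\mathcal S_N|\le N^\gamma/\ell\big)\lesssim\ell^{-c}.$$

**Remark 1.4 (scope).** The threshold $N^{-\gamma}$ is sharp up to constants, but the exponents $c$ are not explicit. We do not construct a scaling limit of the dynamics, and we do not treat $d\ge6$.

We now outline the proof. The exponent $\gamma$ has a second meaning: shifting the field by $r^{-\gamma}$ in a box of radius $r$ has bounded Cameron–Martin cost. We use this in two directions, with an *arbitrary* configuration outside the box.

1. Applied to the number of clusters crossing an annulus, it bounds the expected number of potentially pivotal edges in the box by $O(r^\gamma)$ (Lemma 4.1). Counting clusters to bound two-arm events goes back to [2].
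2. Combined with a gluing argument, it shows that a box which is likely to be pivotal contains order $r^\gamma$ pivotal edges on average (Lemma 4.2). The gluing adapts the lower bound for quasi-multiplicativity in [7] and uses [14].

Both bounds hold conditionally on the outside, so they pass to mixtures over noisy outside configurations. A contraction over scales absorbs the atypical boxes. This replaces the separation of arms for two correlated copies.

The outcome is a differential inequality $Q\lesssim-tQ'+\text{error}$ for the conditional covariance $Q$ at noise $t$. Comparing pivotal boxes with spectral mass is an idea of [15]. The differential inequality and the stability argument follow the spirit of [17, 21].

**Statements about constants.** Constants $C,c$ are positive and may change from line to line. They depend only on $d$ unless further parameters are indicated. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ when $a\lesssim b\lesssim a$.

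**Organization of this paper.** Section 2 collects notation and tools. Section 3 derives the three theorems from Proposition 3.1. Section 4 proves that proposition assuming Lemmas 4.1 and 4.2, which are established in Section 5.

## 2. Preliminaries

### 2.1. Basic notation

- Let $B_x(r):=x+B(r)$. Let $\mathbb L_x(r)$ be the set of edges with both endpoints in $B_x(r)$, and let $\widetilde B_x(r):=\bigcup_{e\in\mathbb L_x(r)}I_e$. We omit $x$ when it is the origin.
- For each edge $e$ we fix an endpoint $x_e$.
- A *scale* is a power of two that is at least $2^6$.
- An edge is *open* if $\widetilde\phi>0$ on $I_e$, and $\omega$ is the set of open edges. Almost surely, two disjoint lattice sets are connected in $\{\widetilde\phi\ge0\}$ exactly when they are connected in $\omega$. We then write $A\leftrightarrow A'$.

Given $\phi$, the bits $\mathbb 1\{\widetilde\phi\text{ has no zero on }I_e\}$ are independent. For $e=\{x,y\}$, the mean of this bit is $p_e:=1-\exp(-(\phi_x\phi_y)^+/d)$. Set
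$$\sigma_e:=p_e(1-p_e),\qquad \kappa_e:=d^{-1}|\phi_x+\phi_y|(1-p_e).$$
Since $p_e\le\sqrt{(\phi_x\phi_y)^+/d}$, we have $\sigma_e\lesssim\kappa_e$. For a function $F$ of $(\phi,\omega)$, define
$$D_eF:=\mathbb 1_{\{\phi_x,\phi_y>0\}}\big(F(\omega\cup\{e\})-F(\omega\setminus\{e\})\big).$$

### 2.2. Gaussian tools

Let $\mathcal E(u,v):=\frac1{2d}\sum_{\{x,y\}\in\mathbb L^d}(u_x-u_y)(v_x-v_y)$. Lattice functions are extended linearly to the edges. For integers $r\ge1$, fix $b_{x,r}:\mathbb Z^d\to[0,r^{-\gamma}]$ that equals $r^{-\gamma}$ on $B_x(r)$, vanishes outside $B_x(2r-1)$, and satisfies $\mathcal E(b_{x,r},b_{x,r})\asymp1$.

For a scale $r$, let $\mathcal F_x(r)$ be generated by $\{\phi_z\}_{z\notin B_x(r-1)}$ and $\{\beta_e\}_{e\notin\mathbb L_x(r)}$. Given $\mathcal F_x(r)$, the field in $\widetilde B_x(r)$ is the sum of a zero-boundary GFF and the harmonic function $H_{x,r}:=\mathbb E[\phi\mid\mathcal F_x(r)]$. Define
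$$\lambda_x(r):=r^\gamma\max_{B_x(3r/4)}|H_{x,r}| .$$

Let $u$ be finitely supported. The statements (2.1), (2.2) and Lemma 2.1 hold under $\mathbb P$. They also hold under $\mathbb P(\cdot\mid\mathcal F_x(r))$ when the shift is supported in $B_x(r-1)$.

The variable $\mathcal E(u,\phi)$ is centered Gaussian with variance $\mathcal E(u,u)$, and the law of $\widetilde\phi+u$ has density $\exp(\mathcal E(u,\phi)-\frac12\mathcal E(u,u))$. By Cauchy–Schwarz,
$$\mathbb P(\widetilde\phi+u\in\mathsf F)\le e^{\mathcal E(u,u)/2}\,\mathbb P(\widetilde\phi\in\mathsf F)^{1/2}. \tag{2.1}$$
If $F$ depends on finitely many coordinates of $\omega$, differentiating $\mathbb E[F(\widetilde\phi+su)]$ at $s=0$ in two ways gives
$$\mathbb E[F\,\mathcal E(u,\phi)]=\sum_{e=\{x,y\}}\mathbb E\big[d^{-1}(u_x\phi_y+u_y\phi_x)(1-p_e)\,D_eF\big]. \tag{2.2}$$
When $\phi_x,\phi_y>0$, the coefficient of $D_eF$ lies between $\kappa_e\min(u_x,u_y)$ and $\kappa_e\max(u_x,u_y)$.

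**Lemma 2.1.** *Let $b=b_{z,s}$, and let $f$ be an increasing $[0,1]$-valued function of $\widetilde\phi$. If $\mathbb E[f(\widetilde\phi)-f(\widetilde\phi-Lb)]\ge\eta$, then $\mathbb E[f\,\mathcal E(b,\phi)]\ge c(\eta,L)$.*

*Proof.* Put $\zeta:=\mathcal E(b,\phi)$ and $v:=\mathcal E(b,b)\asymp1$. The field $\widetilde\phi-\zeta b/v$ is independent of $\zeta$. Hence $F(a):=\mathbb E[f\mid\zeta=a]$ is nondecreasing, and $\mathbb E[F(\zeta)-F(\zeta-Lv)]\ge\eta$. It follows that $F(A)-F(-A)\ge\eta/2$ for some $A=A(\eta,L)$. Integration by parts gives $\mathbb E[F(\zeta)\zeta]=v\int\varphi\,\mathrm dF$, where $\varphi$ is the density of $\zeta$. This is at least $c(\eta,L)$. ∎

**Lemma 2.2.** *Let $r,R$ be scales and $q\ge1$.*

1. *$\mathbb E[\lambda_z(r)^q]\le C(q)$. If $B_z(r)\subset B_x(3R/4)$, then*
$$\mathbb E[\lambda_z(r)^q\mid\mathcal F_x(R)]^{1/q}\le(r/R)^\gamma\lambda_x(R)+C(q).$$
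2. *If $\mathsf F$ depends only on $\widetilde\phi$ in $\widetilde B_x(r/2)$, then $\mathbb P(\mathsf F\mid\mathcal F_x(r))\lesssim e^{C\lambda_x(r)^2}\,\mathbb P(\mathsf F)^{1/2}$.*

*Proof.* (1) On $B_z(r)$, the difference $H_{z,r}-H_{x,R}$ is a centered Gaussian harmonic function, independent of $\mathcal F_x(R)$. Its variance on $B_z(7r/8)$ is $O(r^{2-d})$. By the mean value inequality, its maximal modulus on $B_z(3r/4)$ is at most a constant times its average modulus on $B_z(7r/8)$. This proves the conditional bound. The unconditional bound is proved in the same way.

(2) Let $H,H'$ be two realizations of $H_{x,r}$, with corresponding values $\lambda,\lambda'$. Take a cutoff $\chi$ that equals $1$ on $B_x(r/2)$, vanishes outside $B_x(3r/4-1)$, and has gradient $O(1/r)$. For harmonic $h$,
$$\mathcal E(\chi h,\chi h)=\tfrac1{2d}\sum_{\{y,z\}}h_yh_z(\chi_y-\chi_z)^2 .$$
Thus $\chi(H-H')$ has energy $O((\lambda+\lambda')^2)$. By (2.1), $\mathbb P(\mathsf F\mid H)^2\le e^{C(\lambda+\lambda')^2}\mathbb P(\mathsf F\mid H')$. Now average over $H'$ on $\{\lambda'\le C\}$, an event of probability at least $\frac12$. ∎

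### 2.3. Crossing clusters

The following is the diameter-to-capacity case of [14, Theorem 1.1]. For bounded $r$ it is trivial.

**Lemma 2.3.** *For every $\eta>0$ there exists $a>0$ such that for all $r\ge1$, with probability at least $1-\eta$, every component of $\omega\cap\mathbb L(2r)$ of diameter at least $r$ has capacity at least $ar^{d-2}$.*

Let $\mathcal N_x(r)$ be the number of components of $\omega\cap\mathbb L_x(2r)$ that meet both $B_x(r)$ and $\partial B_x(2r)$.

**Lemma 2.4.** *For all $r,k\ge1$, $\mathbb P(\mathcal N_x(r)\ge k)\lesssim e^{-ck}$.*

*Proof.* Couple $\widetilde\phi$ with the loop soup so that sign clusters are loop clusters [18, Proposition 2.1]. Fix a small $\delta>0$. We may assume that $r$ is large. Cover $B_x(r)$ by $O(1)$ boxes $B_z(\delta^2r)$ with $z\in B_x(r)$. It suffices to count the components of $\{\widetilde\phi>0\}\cap\widetilde B_x(2r)$ that meet one given such box and $\partial B_x(2r)$. Each of them contains a path in $\widetilde B_z(\delta r)$ from $B_z(\delta^2r)$ to $\partial B_z(\delta r)$.

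Suppose first that this path meets a loop which reaches $\partial B_z(r/2)$. Then the component contains a forward crossing of that loop, namely a piece running from an arrival at $\partial B_z(\delta r)$ to the next visit to $\partial B_z(r/2)$. By [7, Lemma 2.11], the total number of forward crossings is at least $l$ with probability at most $(C\delta)^{(d-2)l}$.

Otherwise, the component contains a cluster of loops avoiding $\partial B_z(r/2)$ that joins $B_z(\delta^2r)$ to $\partial B_z(\delta r)$. Explore such clusters one at a time. Given those already found, the remaining loops are dominated by a loop soup. By (1.1), another one exists with conditional probability at most $C\delta^\gamma\le\frac12$.

Both counts have exponential tails, and the lemma follows. ∎

**Lemma 2.5.** *As $L\to\infty$,*
$$\sup_{r\ge1}\mathbb P\big(B(r)\overset{>Lr^{-\gamma}}{\longleftrightarrow}\partial B(2r)\big)\to0 .$$

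*Proof.* Put $h:=Lr^{-\gamma}$. By [18, Proposition 6.3], $\frac12(\widetilde\phi-h)^2$ has the law of the sum of $\frac12(\widetilde\phi')^2$ and the local time field of independent random interlacements at level $h^2/2$. Components of $\{\widetilde\phi>h\}$ are bounded, so they contain no interlacement trajectory. Each of them is therefore a sign cluster of $\widetilde\phi'$ missed by the interlacements.

A set $A$ is missed with probability $e^{-h^2\mathrm{cap}(A)/2}$. By Lemma 2.3, the probability in question is at most $2\eta+2\,\mathbb E[\mathcal N(r)]e^{-aL^2/2}$. Lemma 2.4 bounds $\mathbb E[\mathcal N(r)]$. Let $L\to\infty$ and then $\eta\to0$. ∎

### 2.4. Spectral decomposition

Let $F$ be a function of $\phi$ and finitely many of the bits from Section 2.1. Let $F=\sum_SF_S$ be its Fourier–Walsh decomposition given $\phi$, so that $F_\emptyset=\mathbb E[F\mid\phi]$. If $F$ is a function of $(\phi,\omega)$, then
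$$\sum_{S\ni e}\mathbb E[F_S^2\mid\phi]=\sigma_e\,\mathbb E[(D_eF)^2\mid\phi].$$

It is convenient to work with a slowed-down noise. Let $T_t$ be the Markov operator that resamples each $\beta_e$ independently with probability $1-e^{-t\sigma_e}$. Writing $\sigma(S):=\sum_{e\in S}\sigma_e$, we have
$$T_tF=\sum_Se^{-t\sigma(S)}F_S,\qquad T_\infty F=\mathbb E[F\mid\phi].$$
Let $T_t^{x,r}$ be the same operator acting only on edges outside $\mathbb L_x(r)$. Set
$$Q_F(t):=\sum_{S\ne\emptyset}\mathbb E\big[F_S^2e^{-2t\sigma(S)}\big].$$

We use four properties.

**(T1)** These operators preserve positivity and commute with multiplication by functions of $\phi$. The quantity $\mathbb E[(T_t^{x,r}F)^2\mid\phi]$ decreases in $t$ and increases as the set $\mathbb L_x(r)$ grows.

**(T2)** The rates of edges outside $\mathbb L_x(r)$ are $\mathcal F_x(r)$-measurable. Hence
$$T_t\mathbb E[F\mid\mathcal F_x(r)]=\mathbb E[T_tF\mid\mathcal F_x(r)]=\mathbb E[T_t^{x,r}F\mid\mathcal F_x(r)].$$

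**(T3)** If $F^\sharp:=\mathbb E[F^2\mid\mathcal F_x(r)]^{1/2}$, then $\|T_tF\|\le\|T_tF^\sharp\|$.

Indeed, $\|T_tF\|^2=\mathbb E[F(\phi,\beta)F(\phi,\beta')]$, where $\beta'$ arises from $\beta$ by noise $2t$. Condition on $\mathcal F_x(r)$ and $\{\beta'_e\}_{e\notin\mathbb L_x(r)}$, and apply Cauchy–Schwarz.

**(T4)** Suppose that for each $x$, an $\mathcal F_x(r)$-measurable variable $\Xi_x$ bounds the oscillation of $F$ in $\{\beta_e\}_{e\in\mathbb L_x(r)}$. Then $Q_F(t)\le r^{-d}\sum_x\|T_t\Xi_x\|^2$.

Indeed, the sets $S$ meeting $\mathbb L_x(r)$ contribute at most the mean variance of $T_t^{x,r}F$ in these bridges, which is at most $\|T_t\Xi_x\|^2$. Every edge lies in at least $r^d$ of the sets $\mathbb L_x(r)$.

## 3. Proofs of Theorems 1.1–1.3

In this section we prove the theorems assuming Proposition 3.1. Put $r_1:=2^{10}$. Let $r_*\ge8r_1$ be a scale and let $M\ge1$. A pair of non-empty sets $U,V\subset\mathbb Z^d$ is *$(r_*,M)$-regular* if:

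- no box of radius $r_*$ meets both sets;
- each set is a union of boxes of radius $r_*$;
- $V\supset\mathbb Z^d\setminus B(Mr_*)$.

For such a pair, define $f:=\mathbb 1_{\{U\leftrightarrow V\}}$ and
$$\mathsf E_x(r):=\{f(\omega\cup\mathbb L_x(r))\neq f(\omega\setminus\mathbb L_x(r))\},\qquad J:=\sum_e\mathbb E[\kappa_eD_ef].$$
The event $\mathsf E_x(r)$ says that the box is pivotal. It belongs to $\mathcal F_x(r)$ and increases with the box.

**Proposition 3.1.** *There exists $c_1>0$ such that the following hold for every $(r_*,M)$-regular pair.*

1. *For every scale $r\in[r_1,r_*]$ and every $t\in[r^{-\gamma},\infty]$,*
$$r^{-d}\sum_x\|T_t\mathbb 1_{\mathsf E_x(r)}\|^2\lesssim M^d(r/r_*)^{c_1}. \tag{3.1}$$
2. *One has*
$$J\lesssim\sum_S\mathbb E[f_S^2\sigma(S)]+M^d,\qquad \sum_S|S|^2\,\mathbb E[f_S^2]\lesssim r_*^\gamma J+M^{2d}r_*^{2\gamma}.$$

We first compare both noises with $T_t$.

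**Lemma 3.2.** *For both noises and $F$ as in Section 2.4,*
$$\|\mathcal T_\epsilon F\|^2\le\mathbb E[F\,\mathcal T_\epsilon F]\le\sum_S\mathbb E\big[F_S^2e^{-\epsilon\sigma(S)/7}\big].$$

*Proof.* The first inequality holds because $\mathcal T_\epsilon$ is a nonnegative self-adjoint contraction. For (R), the second follows from $\mathcal T_\epsilon F_S=(1-\epsilon)^{|S|}F_S$.

For (OU), $\mathcal T_\epsilon$ is the tensor product of the Ornstein–Uhlenbeck operators on $\phi$ and on $\beta$. Dropping the first factor increases the quadratic form. So it suffices to show that, for fixed $\phi$, the correlation between a bit and its perturbed version, which is nonnegative, is at most $1-\epsilon\sigma_e/7$.

Write $p_e=\mathbb P(Z\le a)$ with $Z$ standard normal, so that $\sigma_e\le e^{-a^2/2}$. Borell's theorem [5] states that half-spaces are the most noise-stable sets of a given Gaussian measure. Hence the bit changes from $1$ to $0$ with probability at least
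$$\frac1{2\pi}\int_0^{\arcsin\epsilon}e^{-a^2/(1+\cos\theta)}\,\mathrm d\theta\ge\frac{\epsilon\sigma_e^2}{7}.$$
One minus the correlation equals this flipping probability divided by $\sigma_e$. ∎

### 3.1. Proof of Theorem 1.2

In this subsection constants, but not exponents, may depend on the sets. We may assume that $N$ and $\epsilon N^\gamma$ are large and that $\delta$ is small, since (1.4) is trivial otherwise.

For large $M$, add $\mathbb Z^d\setminus B(MN)$ to each $NV_i$, and let $g$ be the resulting version of $g_N$. By (1.1), $\|g-g_N\|\lesssim M^{-\gamma/2}$. All pairs are now $(r_*,CM)$-regular for some $r_*\asymp N$. Let $\mathsf E^i_x(r)$ be their pivotal events, defined with $-\widetilde\phi$ for negative connections. Changing the field inside $\widetilde B_x(r)$ changes $g$ by at most $\Xi_x(r):=\sum_i\mathbb 1_{\mathsf E^i_x(r)}$.

**The bridges.** For $t\in(0,1]$, apply (T4) and (3.1) with the smallest scale $r\ge r_1$ satisfying $r^{-\gamma}\le t$. (If this scale exceeds $r_*$, the following bound is trivial.) This gives
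$$Q_g(t)\lesssim M^d(tN^\gamma)^{-c}. \tag{3.2}$$
Let $\bar g:=\mathbb E[g\mid\phi]$. By Lemma 3.2,
$$\|\mathcal T_\epsilon(g-\bar g)\|^2\le Q_g(\epsilon/14)\lesssim M^d(\epsilon N^\gamma)^{-c}.$$

**The high frequencies of $\phi$.** We use an explicit finite-range decomposition of the type introduced in [3]. Let $\mathrm P$ be the transition operator of simple random walk. Define polynomials $m_j$ of degree $2^j-1$ by
$$m_j(\cos\theta):=\Big(\frac{\sin(2^{j-1}\theta)}{2^j\sin(\theta/2)}\Big)^2 .$$
Then $m_0=1$, and for $s\in[-1,1)$,
$$m_j(s)-m_{j+1}(s)=\tfrac12 4^j(1-s)m_j(s)^2,\qquad 0\le m_j(s)\le1\wedge\frac{2}{4^j(1-s)}.$$
Hence we may write $\phi=\sum_{i\ge0}2^{i-1/2}m_i(\mathrm P)W^{(i)}$, where the $W^{(i)}$ are independent white noises on $\mathbb Z^d$. The tail $\phi^{\ge j}$ of this series has covariance $G\,m_j(\mathrm P)$.

Choose $j$ with $2\delta N\le2^j<4\delta N$. The quadratic form $F\mapsto\|\mathbb E[F\mid\phi^{\ge j}]\|^2$ acts on the $n$-th Wiener chaos of $\phi$ as the product of the multipliers $m_j$ at the $n$ frequencies. This product is at most $\frac12$ unless all the frequencies belong to $\mathcal G_{\delta N}$. Therefore
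$$\|\bar g-\mathbb E[\bar g\mid\mathcal G_{\delta N}]\|^2\le2\,\mathbb E[\mathrm{Var}(\bar g\mid\phi^{\ge j})].$$

For $i<j$, partition $\mathbb Z^d$ into cubes of side $2^i$, and put $s_i:=2^{i+2}\vee r_1$. Resampling $W^{(i)}$ in a cube changes $\phi$ only inside $B_x(s_i-1)$, for any $x$ in that cube. It therefore changes $\bar g$ by at most $T_\infty\Xi_x(s_i)$. Averaging over $x$ in the cube, the Efron–Stein inequality and (3.1) yield
$$\mathbb E[\mathrm{Var}(\bar g\mid\phi^{\ge j})]\le\sum_{i<j}2^{-id}\sum_x\|T_\infty\Xi_x(s_i)\|^2\lesssim M^d\delta^{c_1}.$$

**Conclusion.** The left-hand side of (1.4) is at most a constant times
$$M^{-\gamma/2}+M^{d/2}\big((\epsilon N^\gamma)^{-c}+\delta^c\big)^{1/2}.$$
Taking $M$ to be a small negative power of $(\epsilon N^\gamma)^{-c}+\delta^c$ completes the proof. ∎

### 3.2. Proofs of Theorems 1.1 and 1.3

The pair $U=B(N)$, $V=\mathbb Z^d\setminus B(2N-1)$ is regular with $r_*\asymp N$ and $M\asymp1$, and $f=\mathbb 1_{\mathsf A_N}$. As in (3.2),
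$$Q_f(t)\lesssim(tN^\gamma)^{-c},\qquad t\in(0,1]. \tag{3.3}$$
The expectation in (1.3) equals $\mathbb E[(f-f_\emptyset)\mathcal T_\epsilon(f-f_\emptyset)]$. So Lemma 3.2 and (3.3) prove (1.3).

By (1.1), $\mathbb P(\mathsf A_N)\gtrsim1$. Taking $t=\ell N^{-\gamma}$ in (3.3) and using $\sigma(S)\le|S|$ gives the lower tail bound in Theorem 1.3. When $\ell>N^\gamma$, the event there is empty.

Let $b:=b_{\mathbf 0,2N}$. By Lemma 2.5, there exists $L=L(d)$ such that $\mathbb E[f(\widetilde\phi)-f(\widetilde\phi-Lb)]\gtrsim1$. Lemma 2.1, Cauchy–Schwarz and (2.2) now give
$$(2N)^{-\gamma}J=\mathbb E[f\,\mathcal E(b,\phi)]\asymp1 . \tag{3.4}$$
Moreover, $\sum_S|S|\,\mathbb E[f_S^2]=\sum_e\mathbb E[\sigma_eD_ef]\lesssim J$. Together with Proposition 3.1(2), this shows that for large $N$,
$$\sum_S\mathbb E[f_S^2\sigma(S)]\asymp\sum_S|S|\,\mathbb E[f_S^2]\asymp N^\gamma,\qquad\sum_S|S|^2\,\mathbb E[f_S^2]\lesssim N^{2\gamma}. \tag{3.5}$$
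This completes the proof of Theorem 1.3.

It remains to prove (1.2). By (3.5) and the Paley–Zygmund inequality, $\sum_S\mathbb E[f_S^2\mathbb 1_{\{\sigma(S)\ge cN^\gamma\}}]\gtrsim1$. Hence Lemma 3.2 gives
$$\mathbb P(\mathsf A_N\triangle\mathsf A_N^\epsilon)=2\,\mathbb E[f(f-\mathcal T_\epsilon f)]\ge2\sum_S\mathbb E\big[f_S^2(1-e^{-\epsilon\sigma(S)/7})\big]\gtrsim(\epsilon N^\gamma)\wedge1 .$$
For (R), the matching upper bound follows from $1-(1-\epsilon)^{|S|}\le\epsilon|S|$ and (3.5).

For (OU), let $h_N$ be the supremum of the levels $h$ at which $\{\widetilde\phi>h\}$ joins $B(N)$ to $\partial B(2N)$. This function is $1$-Lipschitz for the supremum norm, so its gradient in the Cameron–Martin norm is $O(1)$. A shift by $s$ on $B(2N)$ changes probabilities by $O(sN^\gamma)$. Hence $\mathbb P(0<h_N<s)\lesssim sN^\gamma$.

For Lipschitz $F$, differentiating along the rotation $\cos\theta\,\widetilde\phi+\sin\theta\,\widetilde\phi'$ gives the standard bound $\mathbb E|F(\widetilde\phi)-F(\widetilde\phi^\epsilon)|\le\arcsin(\epsilon)\,\mathbb E|\nabla F|$. Apply it to $F=(h_N^+/s)\wedge1$ and let $s\downarrow0$. We obtain $\mathbb P(\mathsf A_N\triangle\mathsf A_N^\epsilon)\lesssim\epsilon N^\gamma$. ∎

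## 4. Proof of Proposition 3.1

Fix a regular pair and a scale $r\le r_*$. Consider the graph of open edges in $B_x(r/2)$, with all vertices of $(U\cup V)\cap B_x(r/2)$ identified. Call a component *marked* if it meets $\partial B_x(r/2)\cup U\cup V$.

For $e\in\mathbb L_x(r/4)$, let $\iota_e^{x,r}$ be the indicator that $\phi$ is positive at both endpoints of $e$ and that, once $e$ is deleted, these endpoints lie in distinct marked components. At most one of $U,V$ meets the box. Consequently
$$0\le D_ef\le\iota_e^{x,r}\,\mathbb 1_{\mathsf E_x(r)}. \tag{4.1}$$
Define
$$\Pi_x(r):=\sum_{e\in\mathbb L_x(r/8)}\kappa_e\iota_e^{x,r},\qquad X_x(r):=r^{-\gamma}\sum_{e\in\mathbb L_x(r/8)}\mathbb E[\kappa_eD_ef\mid\mathcal F_x(r)].$$

The proof rests on two lemmas about a single configuration. Put $K:=2^{12}$.

**Lemma 4.1.** *For every scale $r\le r_*$,*
$$\mathbb E[\Pi_x(r)\mid\mathcal F_x(r)]\lesssim r^\gamma(1+\lambda_x(r))^2 .$$

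**Lemma 4.2.** *For any $\eta,L>0$ there exists $c(\eta,L)>0$ such that for all scales $r$ with $R:=Kr\le r_*$, one has $X_x(R)\ge c(\eta,L)$ on the event*
$$\{\lambda_x(R)\le L\}\cap\{\mathbb P(\mathsf E_x(r)\mid\mathcal F_x(R))\ge\eta\}.$$

Fix $t\in[0,1]$, and write $T:=T_t$ and $T^{x,r}:=T_t^{x,r}$. For an exponent $q=q(d)\ge3$ chosen below, set $Y_x(r):=(1+\lambda_x(r))^q\mathbb 1_{\mathsf E_x(r)}$. Define
$$\mathbf Y(r):=r^{-d}\sum_x\|TY_x(r)\|^2,\qquad \mathbf X(r):=r^{-d}\sum_x\|TX_x(r)\|^2,$$
$$\mathbf J(r):=\sum_e\mathbb E\big[\kappa_e(T^{x_e,r}D_ef)^2\big],\qquad \mathbf I:=\sum_e\mathbb E\big[\sigma_e^2(TD_ef)^2\big].$$
We also put $\Delta(r):=M^dr/r_*$. All constants below are uniform in $t$.

Since $\mathsf E_x(r)$ is empty when $B_x(r)\subset V$, we have $\mathbf Y(r)\lesssim(Mr_*/r)^d$. By (4.1) and Lemma 4.1,
$$X_x(r)\lesssim(1+\lambda_x(r))^2\,\mathbb 1_{\mathsf E_x(r)},\qquad\text{and hence}\qquad\mathbf X(r)\lesssim\mathbf Y(r). \tag{4.2}$$

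### 4.1. Contraction over scales

**Lemma 4.3.** *There exists $C_0$, independent of $q$, such that $\mathbf X(2r)\le C_0\mathbf X(r)$ whenever $2r\le r_*$. Moreover, $q$ can be chosen so that for every scale $r\le r_*$,*
$$\mathbf Y(r)\lesssim\mathbf X(r)+\Delta(r). \tag{4.3}$$

*Proof.* Each edge of $\mathbb L_x(r/4)$ lies in $\mathbb L_z(r/8)$ for at least $cr^d$ points $z\in B_x(r/2)$. For these points, $\mathcal F_x(2r)\subset\mathcal F_z(r)$. Therefore
$$X_x(2r)\lesssim r^{-d}\sum_{z\in B_x(r/2)}\mathbb E[X_z(r)\mid\mathcal F_x(2r)].$$
Apply $T$, use (T2) and Jensen's inequality, and sum over $x$. This proves the first claim.

Choose $\theta\in(0,1/K]$ with $\theta C_0^{12}\le\frac12$, and define $\alpha>0$ by $2\alpha^2K^d=\theta$. Choose $q\ge3$ with $(2K^{-\gamma})^q\le\alpha$. Let $R=Kr\le r_*$ and $Y^\sharp:=\mathbb E[Y_x(r)^2\mid\mathcal F_x(R)]^{1/2}$. We claim that
$$Y^\sharp\le CX_x(R)+\alpha Y_x(R). \tag{4.4}$$

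Note that $Y^\sharp$ vanishes off $\mathsf E_x(R)$. By Lemma 2.2(1), $Y^\sharp\le(K^{-\gamma}\lambda_x(R)+C')^q$ for some $C'=C'(q)$. Put $L:=K^\gamma C'$.

- If $\lambda_x(R)>L$, this bound gives $Y^\sharp\le\alpha Y_x(R)$.
- If $\lambda_x(R)\le L$, then Cauchy–Schwarz gives $Y^\sharp\lesssim\mathbb P(\mathsf E_x(r)\mid\mathcal F_x(R))^{1/4}$. Either $Y^\sharp\le\alpha\mathbb 1_{\mathsf E_x(R)}$, or this probability is bounded below. In the latter case, Lemma 4.2 gives $X_x(R)\gtrsim1\gtrsim Y^\sharp$.

This proves (4.4). By (T3) and positivity of $T$, it follows that
$$\mathbf Y(r)\le C\mathbf X(Kr)+\theta\,\mathbf Y(Kr).$$
Iterate up to the largest $j$ with $K^jr\le r_*$. The first claim and the choice of $\theta$ give
$$\mathbf Y(r)\lesssim\sum_{i<j}2^{-i}\mathbf X(r)+K^{-j}M^d\lesssim\mathbf X(r)+\Delta(r). \qquad∎$$

### 4.2. From pivotal boxes to pivotal edges

**Lemma 4.4.** *For every scale $r\le r_*$,*
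$$\mathbf Y(r)\lesssim r^{-\gamma}\mathbf J(2r)+\Delta(r). \tag{4.5}$$
*Moreover,*
$$\mathbf Y(8r_1)\lesssim\mathbf I+\Delta(r_1). \tag{4.6}$$

*Proof.* Let $L\ge1$. On $\{\lambda_x(r)>L\}$, (4.2) and $q\ge3$ give $TX_x(r)\lesssim L^{-1}TY_x(r)$.

By (4.1), $T^{x,r}D_ef$ vanishes unless $\iota_e^{x,r}=1$. Thus (T2) and Cauchy–Schwarz give
$$(TX_x(r))^2\le r^{-2\gamma}\,\mathbb E[\Pi_x(r)\mid\mathcal F_x(r)]\sum_{e\in\mathbb L_x(r/8)}\mathbb E\big[\kappa_e(T^{x,r}D_ef)^2\mid\mathcal F_x(r)\big].$$
On $\{\lambda_x(r)\le L\}$, bound the first conditional expectation by Lemma 4.1. Then take expectations, use (T1) with $\mathbb L_x(r)\subset\mathbb L_{x_e}(2r)$, and sum over $x$. We obtain
$$\mathbf X(r)\lesssim L^2r^{-\gamma}\mathbf J(2r)+L^{-2}\mathbf Y(r).$$
Insert this into (4.3), and take $L$ large enough to absorb the last term. This proves (4.5).

For (4.6), let $r=8r_1$, a fixed constant. Given $\mathcal F_x(r)$ with $\lambda_x(r)\le L$, the values of $\phi$ in $B_x(r/8)$ are Gaussian, with a fixed non-degenerate covariance and means bounded by $L$. Also $\sigma_e>0$ whenever $\phi$ is positive at both endpoints of $e$.

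Hence there exists $A=A(L)$ such that, for every $e\in\mathbb L_x(r/8)$, the conditional expectation of $\kappa_e$ on the event that both endpoints are positive and $\kappa_e>A\sigma_e$ is at most $1/L$. By (T2) and (4.1), on $\{\lambda_x(r)\le L\}$,
$$TX_x(r)\lesssim A\sum_{e\in\mathbb L_x(r/8)}\mathbb E[\sigma_eTD_ef\mid\mathcal F_x(r)]+L^{-1}TY_x(r).$$
Thus $\mathbf X(r)\lesssim A^2\mathbf I+L^{-2}\mathbf Y(r)$, and we conclude as before. ∎

### 4.3. Stability of pivotal edges

**Lemma 4.5.** *For every scale $r\in[r_1,r_*/8]$,*
$$\mathbf J(r)\lesssim r^\gamma\mathbf Y(8r), \tag{4.7}$$
$$\sum_e\ \sum_{e'\in\mathbb L_{x_e}(2r)\setminus\mathbb L_{x_e}(r)}\mathbb E\big[\kappa_e\kappa_{e'}(T^{x_e,2r}D_eD_{e'}f)^2\big]\lesssim r^{2\gamma}\mathbf Y(8r). \tag{4.8}$$

*Proof.* Fix $z$, and restrict both sums to $e\in\mathbb L_z(r)$. We will bound the restricted sums by constant multiples of $r^\gamma\|TY_z(8r)\|^2$ and $r^{2\gamma}\|TY_z(8r)\|^2$, respectively. Summing over $z$ then proves the lemma. By (T1), we may replace the noise operators by $T^{z,8r}$.

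By (4.1), $T^{z,8r}D_ef\le\iota_e^{z,8r}\,T\mathbb 1_{\mathsf E_z(8r)}$. The last factor is $\mathcal F_z(8r)$-measurable, so Lemma 4.1 gives the first bound.

For the second, cover the pairs $(e,e')$ by $O(1)$ products $\mathbb L_{z_1}(r/32)\times\mathbb L_{z_2}(r/32)$, where $B_{z_1}(r/4)$ and $B_{z_2}(r/4)$ are disjoint subsets of $B_z(6r)$. If $D_eD_{e'}f\ne0$, then each of the two edges is pivotal for some state of the other. Since $\iota_e^{z_1,r/4}$ does not depend on $e'$, and vice versa,
$$|T^{z,8r}D_eD_{e'}f|\le\iota_e^{z_1,r/4}\,\iota_{e'}^{z_2,r/4}\;T\mathbb 1_{\mathsf E_z(8r)}.$$
Apply Lemma 4.1 in the two disjoint boxes in turn, and then Lemma 2.2(1). This gives
$$\mathbb E\big[\Pi_{z_1}(r/4)\,\Pi_{z_2}(r/4)\mid\mathcal F_z(8r)\big]\lesssim r^{2\gamma}(1+\lambda_z(8r))^4,$$
which proves the second bound. ∎

**Lemma 4.6.** *If $r\in[r_1,r_*]$ is a scale and $tr^\gamma\le1$, then $\mathbf Y(r)\lesssim r^{-\gamma}\mathbf I+\Delta(r)$.*

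*Proof.* We may assume $r\le r_*/8$, since otherwise $\mathbf Y(r)\lesssim M^d\lesssim\Delta(r)$. Let $s\in[r_1,r]$ be a scale. Expand $D_ef$ in its Fourier–Walsh series and use $1-e^{-a}\le a$. This gives
$$\mathbf J(2s)-\mathbf J(s)\le2t\sum_e\ \sum_{e'\in\mathbb L_{x_e}(2s)\setminus\mathbb L_{x_e}(s)}\mathbb E\big[\kappa_e\sigma_{e'}^2(T^{x_e,2s}D_eD_{e'}f)^2\big].$$
By (4.8) and $\sigma_{e'}^2\lesssim\kappa_{e'}$, the right-hand side is $O(ts^{2\gamma}\mathbf Y(8s))$. By Lemma 4.3, (4.2) and (4.5),
$$\mathbf Y(8s)\lesssim\mathbf X(s/2)+\Delta(s)\lesssim\mathbf Y(s/2)+\Delta(s)\lesssim s^{-\gamma}\mathbf J(s)+\Delta(s).$$
Therefore
$$\mathbf J(2s)\le(1+Cts^\gamma)\,\mathbf J(s)+Cts^{2\gamma}\Delta(s).$$
The sum of $ts^\gamma$ over the scales $s\le r$ is bounded. Iterating, we get $\mathbf J(2r)\lesssim\mathbf J(r_1)+r^\gamma\Delta(r)$. By (4.7) and (4.6),
$$\mathbf J(r_1)\lesssim\mathbf I+\Delta(r_1). \tag{4.9}$$
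Now apply (4.5). ∎

### 4.4. Conclusion of the proof

**Item (1).** Write $Q:=Q_f$. Since $\sigma_e\le\frac14$ and $t\le1$,
$$-Q'(t)=2\sum_e\mathbb E\big[\sigma_e^2e^{-2t\sigma_e}(TD_ef)^2\big]\ge\mathbf I .$$
For $t\in[r_*^{-\gamma},r_1^{-\gamma}]$, let $r$ be the largest scale with $tr^\gamma\le1$. By (T4) and Lemma 4.6,
$$Q(t)\le\mathbf Y(r)\le-C_1tQ'(t)+C_1M^d(tr_*^\gamma)^{-1/\gamma}, \tag{4.10}$$
where we may take $C_1\ge3$.

Put $\tau:=tr_*^\gamma\ge1$ and $a:=1/C_1\le\frac13$. Since $1/\gamma\ge\frac23$, (4.10) gives
$$\frac{\mathrm d}{\mathrm d\tau}(\tau^aQ)\le M^d\tau^{a-5/3}.$$
The right-hand side is integrable on $[1,\infty)$, and $Q\le1$. Hence $Q(t)\lesssim M^d(tr_*^\gamma)^{-a}$ for all $t\le r_1^{-\gamma}$; for $\tau<1$ this bound is trivial.

By convexity, $-tQ'(t)\le2Q(t/2)$. Inserting this into the second inequality of (4.10) at $t=r^{-\gamma}$, we obtain $\mathbf Y(r)\lesssim M^d(r/r_*)^{a\gamma}$. This proves (3.1) for $t=r^{-\gamma}$, and (T1) extends it to all larger $t$.

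**Item (2).** Take $t=0$. Then $\mathbf J(r)=J$ for every $r$, and $\mathbf I=\sum_S\mathbb E[f_S^2\sigma(S)]$. So the first inequality follows from (4.9).

For the second, write $|S|^2$ as the number of pairs $(e,e')\in S^2$. For $e\ne e'$,
$$\sum_{S\supset\{e,e'\}}\mathbb E[f_S^2]=\mathbb E[\sigma_e\sigma_{e'}(D_eD_{e'}f)^2].$$
We split the pairs into three groups.

- Pairs with $e'\in\mathbb L_{x_e}(r_1)$ contribute at most $C\sum_S|S|\,\mathbb E[f_S^2]\lesssim J$.
- For a scale $r\in[r_1,r_*/8]$, pairs with $e'\in\mathbb L_{x_e}(2r)\setminus\mathbb L_{x_e}(r)$ contribute $O(r^\gamma J+M^dr^{2\gamma})$, by (4.8) and (4.5).
- The remaining pairs are at distance at least of order $r_*$. As in Lemma 4.5, cover them by $O(M^{2d})$ products coming from disjoint boxes of radius $r_*/16$. By Lemmas 4.1 and 2.2(1), each product contributes $O(r_*^{2\gamma})$.

Summing these bounds proves Proposition 3.1, assuming Lemmas 4.1 and 4.2. ∎

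## 5. Proofs of Lemmas 4.1 and 4.2

We take $x$ to be the origin. The condition $V\supset\mathbb Z^d\setminus B(Mr_*)$ is used here only to ensure that $f$ depends on finitely many edges. In particular, the roles of $U$ and $V$ are symmetric.

### 5.1. Proof of Lemma 4.1

In the graph used to define $\iota_e^{\mathbf 0,r}$, let $\Phi$ be the number of marked components that meet $B(r/4)$. Opening an edge of $\mathbb L(r/4)$ lowers $\Phi$ by one if it joins two distinct marked components. Otherwise it leaves $\Phi$ unchanged. Thus
$$D_e\Phi=-\iota_e^{\mathbf 0,r},\qquad e\in\mathbb L(r/4).$$

Moreover, $\Phi\le1+\mathcal N(r/4)$. By Lemmas 2.2(2) and 2.4,
$$\mathbb P(\Phi\ge k\mid\mathcal F(r))\lesssim e^{C\lambda(r)^2-ck},$$
so $\mathbb E[\Phi^2\mid\mathcal F(r)]\lesssim(1+\lambda(r))^4$.

Apply (2.2) to $\Phi$ with $b:=b_{\mathbf 0,r/8}$. This shift affects only edges of $\mathbb L(r/4)$, so all terms have the same sign. By Cauchy–Schwarz,
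$$r^{-\gamma}\,\mathbb E[\Pi(r)\mid\mathcal F(r)]\le-\mathbb E[\Phi\,\mathcal E(b,\phi)\mid\mathcal F(r)]\lesssim(1+\lambda(r))^2. \qquad∎$$

### 5.2. A gluing lemma

We use the following formula of Lupu and Werner [19, (18)]. Consider a GFF on a finite metric graph, with nonnegative boundary values $h$ on a boundary partitioned into $\partial_1$ and $\partial_2$. Then $\partial_1$ and $\partial_2$ are joined by a positive path with probability
$$1-\exp\Big(-2\sum_{v\in\partial_1,\,w\in\partial_2}\mathbb K(v,w)h_vh_w\Big). \tag{5.1}$$
Here $\mathbb K(v,w)$ is the effective conductance between boundary points, that is, the mass of Brownian excursions from $v$ to $w$.

**Lemma 5.1.** *For any $\eta,L>0$ there exists $c(\eta,L)>0$ such that for all scales $r$ with $R:=2^7r\le r_*$, one has $\mathbb P(U\leftrightarrow V\mid\mathcal F(R))\ge c(\eta,L)$ on the event*
$$\{\lambda(R)\le L\}\cap\{\mathbb P(\mathsf E(r)\mid\mathcal F(R))\ge\eta\}.$$

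*Proof.* Write $\mathbb P':=\mathbb P(\cdot\mid\mathcal F(R))$. Constants may depend on $\eta$ and $L$. By regularity, we may assume $V\cap B(R)=\emptyset$. We distinguish two cases.

- **Case 1:** $U\cap B(8r)=\emptyset$. Put $s:=4r$ and $W:=\partial B(R)\cup(U\cap B(R))$.
- **Case 2:** $U\cap B(8r)\ne\emptyset$. Then $U$ contains a box $B_z(r)\subset B(10r)$. Put $s:=16r$ and $W:=\partial B(R)$.

**Step 1: a favorable exploration.** Let $\mathcal K_V$ be the closure of the set of points of $\widetilde B(R)$ joined to $V$ by a positive path. The path may leave $\widetilde B(R)$. Define $\mathcal K_U$ in the same way. Let $\mathcal D$ be the closure of the union of the components of $\{\widetilde\phi<0\}\cap\widetilde B(R)$ that meet $W$.

On $\mathsf E(r)$, the set $\mathcal K_V$ contains a component of $\omega\cap\mathbb L(2r)$ of diameter at least $r$. By Lemmas 2.3 and 2.2(2), there is a constant $a>0$ such that
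$$\mathsf G_V:=\{\mathrm{cap}(\mathcal K_V\cap B(2r))\ge ar^{d-2}\}$$
satisfies $\mathbb P'(\mathsf G_V)\ge\eta/2$. In Case 1, the same holds for the analogous event $\mathsf G_U$.

By Lemmas 2.5 and 2.2(2), there is a constant $L'$ such that, with $\mathbb P'$-probability at least $\frac12$, the field $\widetilde\phi+L'b_{\mathbf 0,2s}$ has no negative path from $B(s)$ to $\partial B(2s)$. By (2.1), the same holds for $\widetilde\phi$ with probability at least $c$. This event forces $\mathcal D\cap\widetilde B(s)=\emptyset$.

All these events are increasing in $\widetilde\phi$. Let $\mathsf G$ be the intersection of $\{\mathcal D\cap\widetilde B(s)=\emptyset\}$ with $\mathsf G_V$, and in Case 1 also with $\mathsf G_U$. By the FKG inequality, $\mathbb P'(\mathsf G)\gtrsim1$.

Explore the set $\mathcal K:=W\cup\mathcal D\cup\mathcal K_V$, together with $\mathcal K_U$ in Case 1, and reveal the field on it. The exploration determines $\mathsf G$ and $\{U\leftrightarrow V\}$. All negative vertices of $W$ are interior to $\mathcal D$, so the revealed boundary values are nonnegative. By the strong Markov property, $\widetilde\phi\ge\psi$ on $\widetilde B(R)\setminus\mathcal K$, where $\psi$ is conditionally a zero-boundary GFF.

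**Step 2: a shift.** Let $u$ be $r^{-\gamma}$ times the probability of hitting $B(s)$ before exiting $B(R-1)$. Then $u$ is superharmonic inside the box, and $\mathcal E(u,u)\lesssim1$.

Let $\bar u$ be the function that is harmonic off $\mathcal K$, with boundary values $r^{-\gamma}$ at points of $\widetilde B(s)$ and $0$ elsewhere. The maximum principle gives $\bar u\le u$. Hence
$$\widetilde\phi+u\ge\psi+\bar u\quad\text{off }\mathcal K .$$
By (2.1), it suffices to show that, given the exploration and on $\mathsf G$, the field $\widetilde\phi+u$ connects $U$ to $V$ with probability at least $c$. We may assume that $\widetilde\phi$ itself does not connect them.

**Step 3: Case 1.** On $\mathsf G$, the set $\mathcal K\cap\widetilde B(s)$ is the union of $\mathcal K_1:=\mathcal K_U\cap\widetilde B(s)$ and $\mathcal K_2:=\mathcal K_V\cap\widetilde B(s)$. These two sets are almost surely disjoint, and $\widetilde\phi+u>0$ on both.

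By (5.1), a positive path of $\psi+\bar u$ joins them with probability $1-\exp(-2r^{2-d}\mathbb K_{12})$. Here $\mathbb K_{12}$ is the total mass of excursions from $\mathcal K_1$ to $\mathcal K_2$ in $\widetilde B(R)\setminus\mathcal K$.

To bound $\mathbb K_{12}$ from below, start a Brownian motion at a uniform point of $B(r)$ and kill it on $\partial B(s)$. By the two capacity bounds, it hits $\mathcal K_1$ and then $\mathcal K_2$ with probability at least $ca^2$. On this event it performs one of the excursions counted by $\mathbb K_{12}$.

On the other hand, its expected local time at any given point is $O(r^{2-d})$. So the expected number of such excursions is $O(r^{2-d}\mathbb K_{12})$. It follows that $\mathbb K_{12}\gtrsim r^{d-2}$, as required.

**Step 4: Case 2.** Here $B_z(r)$ is disjoint from $\mathcal K$. The capacity bound for $\mathcal K_V$ gives $\bar u\gtrsim r^{-\gamma}$ on $B_z(r)$. Let $Z$ be the average of $\psi+\bar u$ over $B_z(r)$. Given the exploration, $Z$ has mean at least $cr^{-\gamma}$ and second moment at most $Cr^{-2\gamma}$.

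Explore the positive cluster of $\psi+\bar u$ attached to $\mathcal K_V\cap\widetilde B(s)$, and let $\mathsf H$ be the event that it meets $B_z(r)$. On $\mathsf H^c$, the remaining field has zero boundary values, so $Z$ has conditional mean zero. Thus $Z$ and $Z\mathbb 1_{\mathsf H}$ have the same mean. By Cauchy–Schwarz, $\mathsf H$ has probability at least $c$. On $\mathsf H$, the field $\widetilde\phi+u$ connects $V$ to $B_z(r)\subset U$. ∎

### 5.3. Proof of Lemma 4.2

Write $\mathbb P':=\mathbb P(\cdot\mid\mathcal F(R))$ and $R':=2^7r=R/32$. Constants may depend on $\eta$ and $L$.

With $\mathbb P'$-probability at least $\eta/2$, we have $\mathbb P(\mathsf E(r)\mid\mathcal F(R'))\ge\eta/2$. By Lemma 2.2(1), there is a constant $L'$ such that $\mathbb P'(\lambda(R')>L')\le\eta/4$. Hence, with $\mathbb P'$-probability at least $\eta/4$, the hypotheses of Lemma 5.1 hold at radius $R'$.

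In that case $\mathsf E(R')$ also occurs, since it is $\mathcal F(R')$-measurable and contains $\mathsf E(r)$. Therefore
$$\mathbb P'\big(\{U\leftrightarrow V\}\cap\mathsf E(R')\big)\ge\eta'$$
for some $\eta'=\eta'(\eta,L)>0$.

On this event, every open path from $U$ to $V$ uses an edge of $\mathbb L(R')$. At least one of its ends lies outside $B(2R')$, so the path crosses from $B(R')$ to $\partial B(2R')$.

Let $b:=b_{\mathbf 0,2R'}$. By Lemmas 2.5 and 2.2(2), there is a constant $L''$ such that $\widetilde\phi-L''b$ has a positive crossing of this annulus with $\mathbb P'$-probability at most $\eta'/2$. Consequently,
$$\mathbb E'\big[f(\widetilde\phi)-f(\widetilde\phi-L''b)\big]\ge\eta'/2 .$$
The shift $b$ affects only edges of $\mathbb L(4R')=\mathbb L(R/8)$. Thus (2.2) and Lemma 2.1 give
$$X(R)\gtrsim\mathbb E'[f\,\mathcal E(b,\phi)]\gtrsim1 .$$
This proves Lemma 4.2, and completes the proofs of Proposition 3.1 and Theorems 1.1–1.3. ∎
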